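\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\QR}{\mathrm{QR}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\GM}{\mathsf{G}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[The QR algorithm in finite precision]{Linearizing coordinates and the convergence of the QR algorithm in finite precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the QR algorithm for complex matrices converges rapidly in floating point arithmetic when the Rayleigh shift is displaced by a random multiple of the last subdiagonal entry. For an $n\times n$ matrix with simple spectrum and eigenvector condition number $\kappa$, and for small unit roundoff $u$, the whole Schur form takes $O(n\log(n\kappa)+n\log\log(1/u))$ steps. For an arbitrary matrix, a Gaussian perturbation then gives backward error $\varepsilon$ in $O(n^3\log(n/\varepsilon))$ operations with $O(\log(n/\varepsilon))$ bits of precision. The proof uses the coordinates that linearize the Toda flow. We show that they are well conditioned on Hessenberg matrices, and that the random step halves their Haar measure.
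\end{abstract}

\maketitle

\section{Introduction}

The QR algorithm \cite{Fr} is the standard method for computing the eigenvalues of a dense matrix. It iterates, on upper Hessenberg matrices, the step
\[
H-s=QR,\qquad \QR_s(H)=RQ+s=Q^*HQ,
\]
where $Q$ is unitary and $R$ is upper triangular. The shift $s$ is chosen anew at each step, so as to drive the last subdiagonal entry to zero. By work of Symes \cite{Sy} and of Deift, Nanda and Tomei \cite{DNT}, the step is the time one map of the flow
\[
X'=[X,\pi_{\mathfrak k}f(X)],\qquad f(z)=\log(z-s),
\]
of the Toda hierarchy. Here $\pi_{\mathfrak k}$ projects onto the skew-Hermitian matrices along the upper triangular matrices with real diagonal.

Coordinates that linearize these flows go back to Moser \cite{Mo}. Leite, Saldanha and Tomei extended them and used them to study shifts for symmetric matrices \cite{LST1,LST2}. Mart\'inez Torres and Tomei \cite{MT} diagonalized the hierarchy on every conjugacy class of complex matrices with simple spectrum. This is the setting in which the convergence of the QR algorithm has been hardest to explain.

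Two difficulties separate a linearization from a convergence theorem. The shift depends on the current matrix, so the iteration is not linear. Moreover, rounding errors and deflations change the conjugacy class. We overcome both for the following version of the algorithm.

\medskip

We work in the standard model of floating point arithmetic with unit roundoff $u$, without overflow or underflow \cite[Chapter 2]{Hi}. The entries of the input $A\in\C^{n\times n}$, $n\ge2$, and the random variables below are rounded when they are read. Exact arithmetic with deflation tolerance $u$ is a special case.

\begin{enumerate}
\item Draw a row vector $\varphi$ of independent standard complex Gaussians. Compute by Householder reflections a Hessenberg form $H=U^*AU$ such that the last row of $U^*$ is proportional to $\varphi$. Put $m=n$.
\item If $m=1$, stop. If $|H_{m,m-1}|\le u$, set this entry to zero, decrease $m$ by one, and repeat (2). This is a {\bf deflation}.
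\item Otherwise, draw $\zeta$ uniformly from the Riemann sphere, that is, with density $\pi^{-1}(1+|\zeta|^2)^{-2}$. Apply to the leading $m\times m$ block of $H$ a QR step with shift
\begin{equation}\label{eq:shift}
s=H_{mm}+\zeta H_{m,m-1}.
\end{equation}
Update the remaining columns of $H$ and the matrix $U$, and return to (2).
\end{enumerate}

The step is computed by Givens rotations (Section \ref{sec:givens}) and costs $O(n^2)$ operations. The choice $\zeta=0$ would give the classical Rayleigh shift.

For a matrix with simple spectrum, let $g$ be the smallest distance between two eigenvalues. Let $V$ be a matrix of unit eigenvectors, and put $\kappa=\|V^{-1}\|$. This is the usual eigenvector condition number up to a factor $\sqrt n$.

Our main result bounds the total number of steps, over all the eigenvalues.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $A$ have simple spectrum and $\|A\|\le1$, let $0<p<1$, and suppose that $u\le (gp/2n\kappa)^C$. Then, with probability at least $1-p$, the algorithm stops after at most
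\[
T=C\big(n\log(n\kappa)+n\log\log(1/u)+\log(1/p)\big)
\]
QR steps, and returns an upper triangular matrix $S$ and a matrix $\widehat U$ such that
\[
\|A-USU^*\|+\|\widehat U-U\|\le Cn^3T^2u/p
\]
for some unitary matrix $U$.
\end{theorem}

The gap enters only in the requirement on the precision. A small Gaussian perturbation of the input removes all spectral hypotheses.

\begin{corollary}\label{cor:all}
Let $A_0$ be any complex $n\times n$ matrix with $\|A_0\|\le1$, and let $0<\varepsilon,p<1/2$. Put $\ell=\log(n/\varepsilon p)$. Applied to a suitable Gaussian perturbation of $A_0$, the algorithm computes, with probability at least $1-p$, a Schur decomposition of $A_0$ with backward error $\varepsilon$. It uses $O(n\ell)$ QR steps, $O(n^3\ell)$ arithmetic operations, and $O(\ell)$ bits of precision.
\end{corollary}

\medskip

Theorem \ref{thm:main} rests on two properties of the linearizing coordinates. The first is that they are well conditioned, uniformly over the unreduced Hessenberg matrices (those with no zero subdiagonal entry). As a consequence, long sequences of QR steps are forward stable.

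\begin{theorem}\label{thm:stable}
There is an absolute constant $C$ with the following property. Let $H_0$ be an unreduced $n\times n$ Hessenberg matrix with simple spectrum and $\|H_0\|\le 1$. Let $s_1,\dots,s_t$ be shifts, and let $N\ge2$ be an upper bound for
\[
n,\quad t,\quad \kappa,\quad 1/g,\quad |s_i|,\quad 1/\operatorname{dist}(s_i,\operatorname{spec}H_0).
\]
If $u\le N^{-C}$, then the exact result $H_t$ of the $t$ steps and the computed result $\widehat H_t$ satisfy
\[
\|D^*\widehat H_tD-H_t\|\le N^Cu
\]
for some diagonal unitary matrix $D$. The moduli of their subdiagonal entries agree up to relative error $N^Cu$.
\end{theorem}

Estimating one step at a time would give a bound of the form $N^{Ct}u$. Notice also that the subdiagonal entries may be arbitrarily small.

The second property explains the choice \eqref{eq:shift}. Let $A$ have eigenvalues $\lambda_1,\dots,\lambda_n$. A row vector $\varphi$ with $y=\varphi V\in(\C^*)^n$ determines a Hessenberg form of $A$ as in (1), up to conjugation by a diagonal unitary matrix. In the coordinates $y$, an exact QR step is the translation
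\begin{equation}\label{eq:translation}
y_j\longmapsto \frac{y_j}{\lambda_j-s}
\end{equation}
of the group $(\C^*)^n$. With the shift \eqref{eq:shift}, the iteration becomes a Markov chain on this group.

\begin{theorem}\label{thm:half}
Let $A$ have simple spectrum, let $P$ be the transition operator of this chain, and let $\nu$ be the Haar measure of $(\C^*)^n$. Then, for every measurable $f\ge0$,
\[
\int Pf\,d\nu=\frac12\int f\,d\nu .
\]
\end{theorem}

Thus a bounded density is at least halved by every step, and the chain has to leave any set of moderate volume. The factor $1/2$ depends neither on $n$ nor on the departure of $A$ from normality.

\medskip

Wilkinson \cite{Wi2} proved global convergence of his shift for symmetric tridiagonal matrices. For nonsymmetric matrices the classical shifts can fail or stagnate \cite{BS,Da}, and the problem of proving rapid convergence for some shift was a long-standing one \cite{Sm}.

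The closest earlier results are those of Banks, Garza-Vargas and Srivastava. In exact arithmetic, they obtain each deflation at level $\delta$ in $O(\log(1/\delta))$ iterations \cite{BGS1}. Their iterations have degree about $\log\kappa\log\log\kappa$ and require the approximate eigenvalues of a corner of that size. In floating point arithmetic, and for the problem of Corollary \ref{cor:all} with fixed $p$, they need $O(n^3\ell^2\log^2\ell)$ operations with $O(\ell^2\log\ell)$ bits, together with subproblems solved in higher precision \cite{BGS2}.

They ask whether $O(\ell)$ bits suffice for the QR algorithm. They identify the obstacle as the forward instability of a sequence of steps, for which they pay a number of bits proportional to its length; see \cite{PL} for the instability of a single step. Theorem \ref{thm:stable} removes this obstacle, and Corollary \ref{cor:all} attains the precision they ask for, with a shift that reads two entries of the matrix.

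The same question for arbitrary algorithms is Problem 3.3 in \cite{Am}. Colbrook \cite{Co} recently solved it by spectral divide and conquer, with $O(n^3\ell^2)$ operations. Spectral bisection runs in nearly matrix multiplication time, but its analysis in \cite{BGKS} requires more bits.

\medskip

Several ingredients come from elsewhere. Regularization by a Gaussian perturbation is used as in \cite{BGKS}, and shifts are perturbed at random in \cite{BGS2} to keep them away from the spectrum. The shift \eqref{eq:shift} has the law of an oblique Rayleigh quotient with a Gaussian test vector. Oblique quotients occur in Newton's method for eigenpairs \cite{PW}, and Gaussian test spaces are used for eigenvector extraction in \cite{Sh}.

We have not tried to make the constant $C$ small. Our results use complex arithmetic, and they make no claim about the deterministic shifts of Wilkinson and Francis.

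\section{Hessenberg matrices with simple spectrum}\label{sec:coordinates}

In this section we introduce the coordinates, estimate their conditioning in both directions, and prove Theorem \ref{thm:stable}.

\subsection{Frames and coordinates}

Let $\cH_m$ be the set of unreduced upper Hessenberg matrices of size $m$. For $H\in\cH_m$ we write
\[
b_k=H_{k+1,k},\qquad a=H_{mm},\qquad b=b_{m-1}.
\]

Fix a matrix $A$ with $\|A\|\le1$, simple eigenvalues $\lambda_1,\dots,\lambda_n$, and unit eigenvectors $v_1,\dots,v_n$. For $J\subset\{1,\dots,n\}$, let $V_J$ be the matrix with columns $v_j$, $j\in J$. Fix also a number $N\ge\max(2,n,\kappa,1/g)$.

We write $O_N(x)$ for a quantity of norm at most $N^cx$, and we call a nonnegative number {\bf small} if it is at most $N^{-c}$. In both cases $c$ is a sufficiently large absolute constant, which may vary from one occurrence to the next.

An {\bf $\alpha$-frame on $J$} for a matrix $B$ of size $m=|J|$ is an invertible matrix $X$, together with numbers $\mu_j$, $j\in J$, such that
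\[
BX=X\diag(\mu_j),\qquad |\mu_j-\lambda_j|\le\alpha,\qquad \|X^*X-V_J^*V_J\|\le\alpha .
\]
The singular values of $V_J$ lie in $[1/\kappa,\sqrt n]$. Hence, if $\alpha$ is small,
\begin{equation}\label{eq:tame}
\|X\|,\|X^{-1}\|\le 2N,\qquad |\mu_i-\mu_j|\ge 1/2N\quad(i\neq j),\qquad B=O_N(1).
\end{equation}

The {\bf coordinates} of $B$ are the entries $y_j$ of the last row $y=e_m^*X$. For vectors with nonzero entries we write
\[
y'\approx_\beta y\quad\text{if}\quad y'_j=\gamma e^{\theta_j}y_j,\quad\text{with }\gamma\in\C^*\text{ and }|\theta_j|\le\beta\text{ for all }j.
\]

Let $H\in\cH_m$. Back substitution gives polynomials $P_m=1,P_{m-1},\dots,P_1$ with the following property. If a vector $x$ satisfies rows $i+1,\dots,m$ of the system $(z-H)x=0$, then
\begin{equation}\label{eq:hyman}
x_j=P_j(z)x_m,\qquad j\ge i.
\end{equation}
In particular, no coordinate of $H$ vanishes. Conversely, a Hessenberg matrix with a frame and no vanishing coordinate is unreduced, because $b_k=0$ would give an eigenvector supported in the first $k$ positions.

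\begin{lemma}\label{lem:step}
Let $H\in\cH_m$ have an $\alpha$-frame $(X,\mu)$ with coordinates $y$, and let $s$ not be an eigenvalue of $H$. Then $\QR_s(H)$ belongs to $\cH_m$ and has the $\alpha$-frame $(Q^*X,\mu)$, whose coordinates are $R_{mm}\,y_j/(\mu_j-s)$.
\end{lemma}

\begin{proof}
We have $Q^*=R(H-s)^{-1}$. Therefore $Q^*HQ=RHR^{-1}\in\cH_m$, and $e_m^*Q^*X=R_{mm}e_m^*(H-s)^{-1}X$.
\end{proof}

\begin{remark}
The $y_j$ are complex versions of Moser's norming constants. Under \eqref{eq:translation}, the ratio $y_k/y_j$ is multiplied by $(\lambda_j-s)/(\lambda_k-s)$. The modulus of this number is the multiplier of the variable $Z_{jk}$ of \cite{MT}.
\end{remark}

\subsection{Conditioning of the coordinates}

The coordinates can be exponentially small in $n$, so ordinary perturbation theory gives no useful bound on their relative error. The Hessenberg structure does.

\begin{lemma}\label{lem:key}
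Let $H\in\cH_m$ have simple spectrum, and let $Hx=\mu x$. Let $r>0$ be less than the distance from $\mu$ to the other eigenvalues, and expand
\[
\mathcal R(z)=(z-H)^{-1}=\frac{\Pi}{z-\mu}+K+O(z-\mu).
\]
Then, for every upper triangular matrix $E$,
\[
|e_m^*KEx|\le 2m\,|x_m|\,\max_{|z-\mu|=r}\|\mathcal R(z)\|\sum_{i\le j}|E_{ij}|.
\]
\end{lemma}

\begin{proof}
Applying \eqref{eq:hyman} to $x$ and to the $i$-th column of $\mathcal R(z)$, we get
\[
x_j=P_j(\mu)x_m,\qquad \mathcal R_{ji}(z)=P_j(z)\mathcal R_{mi}(z)\quad (i\le j).
\]
Thus $e_m^*KEx=x_m\sum_{i\le j}E_{ij}K_{mi}P_j(\mu)$, and we have to bound $K_{mi}P_j(\mu)$.

Following Mahler \cite{Ma}, let $\GM(f)$ be the geometric mean of $|f|$ on the circle $|z-\mu|=r$. It is multiplicative, and $\GM(z-w)=\max(r,|\mu-w|)$. By factoring, every polynomial $f$ of degree at most $m$ satisfies
\[
|f(\mu)|\le\GM(f),\qquad |f'(\mu)|\le\frac mr\,\GM(f).
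\]

Put $F(z)=(z-\mu)\mathcal R_{mi}(z)$, so that $K_{mi}=F'(\mu)$. By Cramer's rule, $F=f/q$, where $f$ and $q$ have degree less than $m$ and the roots of $q$ are the other eigenvalues. Since $|q(\mu)|=\GM(q)$, we obtain $|F'(\mu)|\le (2m/r)\GM(F)$. Hence
\[
|K_{mi}P_j(\mu)|\le\frac{2m}{r}\,\GM(FP_j)=2m\,\GM(\mathcal R_{ji})\le 2m\max_{|z-\mu|=r}\|\mathcal R(z)\|.\qedhere
\]
\end{proof}

We call a Hessenberg matrix $H'$ an {\bf $\epsilon$-perturbation} of $H\in\cH_m$ if the upper triangular part of $H'-H$ has norm at most $\epsilon$, and $b_k'=e^{\epsilon_k}b_k$ with $|\epsilon_k|\le\epsilon$ for all $k$. These are the errors that a computed QR step commits (Lemma \ref{lem:givens}).

\begin{lemma}\label{lem:perturb}
Let $B$ have an $\alpha$-frame $(X,\mu)$ with coordinates $y$, and let $\alpha$ and $\epsilon$ be small.
\begin{enumerate}[(i)]
\item If $\|E\|\le\epsilon$, then $B+E$ has an $(\alpha+O_N(\epsilon))$-frame $(X',\mu')$ with $X'-X=O_N(\epsilon)$.
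\item If moreover $B\in\cH_m$ and $E$ is upper triangular, then the coordinates of this frame are $y_j'=e^{O_N(\epsilon)}y_j$.
\item If $B\in\cH_m$, then every $\epsilon$-perturbation of $B$ has an $(\alpha+O_N(\epsilon))$-frame with coordinates $y'\approx_{O_N(\epsilon)}y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along $B+\tau E$, $0\le\tau\le1$, we transport the eigenpairs by the equations
\[
\dot\mu_j=\operatorname{tr}(\Pi_jE),\qquad \dot x_j=K_jEx_j,
\]
where $\Pi_j$ and $K_j$ are the coefficients of the resolvent at $\mu_j$. As long as \eqref{eq:tame} holds with $2N$ in place of $N$, the matrices $\Pi_j$ and $K_j$ are $O_N(1)$. So is the resolvent on the circles $|z-\mu_j|=1/8N$. The derivatives are then $O_N(\epsilon)$, and since $\epsilon$ is small these bounds persist up to $\tau=1$. This proves (i).

In (ii) the path stays in $\cH_m$, and Lemma \ref{lem:key} shows that $\dot y_j/y_j=O_N(\epsilon)$.

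For (iii), let $B'$ be the perturbed matrix. Take the diagonal matrix $D$ with $D_{mm}=1$ and $D_{k+1,k+1}/D_{kk}=e^{\epsilon_k}$. Then $D=I+O_N(\epsilon)$, and $E=D^{-1}B'D-B$ is upper triangular and $O_N(\epsilon)$. If $X'$ is the frame of $B+E$ given by (ii), then $DX'$ is the required frame.
\end{proof}

We now go in the opposite direction, from the coordinates to the matrix.

\begin{lemma}\label{lem:inverse}
Let $H,H'\in\cH_m$ have $\alpha$-frames on the same set, with coordinates $y'\approx_\alpha y$, and let $\alpha$ be small. Then $|b_k'|=e^{O_N(\alpha)}|b_k|$ for all $k$, and $D^*H'D-H=O_N(\alpha)$ for some diagonal unitary matrix $D$.
\end{lemma}

\begin{proof}
Let $X'X^{-1}=WB$ be the polar decomposition, with $W$ unitary. The Gram matrices of the two frames are close, so $B=I+O_N(\alpha)$. It follows that $W^*H'W-H=O_N(\alpha)$. We show that $W$ is nearly diagonal.

In the $k$-th exterior power of the space of row vectors, consider
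\[
\Omega_k=e_m^*\wedge e_m^*H\wedge\dots\wedge e_m^*H^{k-1}=\tau_k\;e_m^*\wedge\dots\wedge e_{m-k+1}^*,
\]
where $\tau_k=b_{m-1}^{k-1}b_{m-2}^{k-2}\cdots b_{m-k+1}$. Let $w_j$ be the rows of $X^{-1}$ and let $w_I$ be their exterior products. Since $e_m^*H^i=\sum_j y_j\mu_j^iw_j$, Vandermonde's formula gives
\[
\Omega_k=\sum_{|I|=k}\ \prod_{i\in I}y_i\prod_{i<j\text{ in }I}(\mu_j-\mu_i)\ w_I .
\]

Let $\widehat\Pi_i$ be the derivation of the exterior power induced by the spectral projection $\Pi_i$ of $H$. It fixes $w_I$ if $i\in I$, and annihilates it otherwise. Its norm is at most $k\|\Pi_i\|=O_N(1)$. Write
\[
y_i'=\gamma e^{\theta_i}y_i,\qquad \mu_j'-\mu_i'=e^{\theta_{ij}}(\mu_j-\mu_i),
\]
with $\theta_i,\theta_{ij}=O_N(\alpha)$. The rows $w'_j$ of $X'^{-1}$ satisfy $w_j'WB=w_j$. Therefore
\[
\Omega_k'\,{\textstyle\bigwedge^k}(WB)=\gamma^k\,\Omega_k\exp\Big(\sum_i\theta_i\widehat\Pi_i+\sum_{i<j}\theta_{ij}\widehat\Pi_i\widehat\Pi_j\Big).
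\]
Both the exponential and $\bigwedge^kB$ are $I+O_N(\alpha)$, so
\begin{equation}\label{eq:plucker}
\Omega_k'\,{\textstyle\bigwedge^k}W=\gamma^k\big(\Omega_k+O_N(\alpha)|\tau_k|\big).
\end{equation}

Taking norms, first for $k=1$, we find that $|\gamma|$ and all the ratios $|\tau_k'/\tau_k|$ are $e^{O_N(\alpha)}$. Since $b_{m-k}=\tau_{k+1}\tau_{k-1}/\tau_k^2$, with $\tau_0=1$, the first assertion follows.

Equation \eqref{eq:plucker} also describes the $k\times k$ minors of the last $k$ rows of $W$. The minor in the last $k$ columns has modulus $1+O_N(\alpha)$, and the others are $O_N(\alpha)$. By Cramer's rule, the lower left $k\times(m-k)$ block of $W$ is $O_N(\alpha)$. As $W$ is unitary, the opposite block has the same Frobenius norm. This holds for every $k$, so $W=D+O_N(\alpha)$ with $D$ diagonal and unitary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Take $A=H_0$, with its $0$-frame $V$ and coordinates $y$. By Lemma \ref{lem:step}, $H_t$ has a $0$-frame with coordinates proportional to
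\[
z_j=y_j\prod_{i\le t}(\lambda_j-s_i)^{-1}.
\]
By Lemma \ref{lem:givens}, a computed step is an exact step preceded and followed by an $O_N(u)$-perturbation. Lemmas \ref{lem:step} and \ref{lem:perturb} show that each step adds $O_N(u)$ to the parameter $\alpha$ of the frame. Thus $\alpha=O_N(tu)$ throughout.

Each step divides the $j$-th coordinate by $\mu_j-s_i=e^{O_N(\alpha)}(\lambda_j-s_i)$, up to a common factor and a factor $e^{O_N(u)}$. So the coordinates of $\widehat H_t$ are $\approx_\beta z$, with $\beta=O_N(t^2u)$. Since $t\le N$, Lemma \ref{lem:inverse} completes the proof.
\end{proof}

\section{The random shift and the Haar measure}\label{sec:haar}

In this section we compute the law of the shift in terms of the coordinates and prove Theorem \ref{thm:half}.

\medskip

Let $\Lambda=\diag(\lambda_j)$ and let $|J|\ge2$. For a row vector $w\in\C^n$, with restriction $w_J$ to $J$, put
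\[
\|w\|_J^2=w_J(V_J^*V_J)^{-1}w_J^*.
\]
We use the same symbol for the induced norm on exterior products. For $z\in(\C^*)^n$ and $s\in\C$, define
\[
\rho_J(z,s)=\frac{\|z\wedge z\Lambda\|_J^2}{\pi\,\|z(\Lambda-s)\|_J^4}.
\]
Given $H\in\cH_m$, the shift $s=a+\zeta b$ has density
\[
\rho_H(s)=\frac{|b|^2}{\pi(|b|^2+|s-a|^2)^2}.
\]

\begin{lemma}\label{lem:density}
Let $H\in\cH_m$ have an $\alpha$-frame on $J$ with coordinates $y\approx_\beta z_J$. If $\alpha$ and $\beta+\alpha/|b|$ are small, then, uniformly in $s$,
\[
\rho_H(s)=e^{O_N(\beta+\alpha/|b|)}\rho_J(z,s).
\]
\end{lemma}

\begin{proof}
The two densities are of the form $(\min f)^2/\pi f(s)^4$, for the functions
\[
f_H(s)=\|e_m^*(H-s)\|=\frac{\|y(\diag(\mu)-s)X^{-1}\|}{\|yX^{-1}\|},\qquad f_J(s)=\frac{\|z(\Lambda-s)\|_J}{\|z\|_J}.
\]
We pass from $f_H$ to $f_J$ in three stages. Replacing $\mu_j$ by $\lambda_j$ changes $f_H$ by $O_N(\alpha)$. This is a relative change $O_N(\alpha/|b|)$, because $f_H\ge|b|$.

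Next, the norm $\|wX^{-1}\|$ depends only on $X^*X$. Replacing $X^*X$ by $V_J^*V_J$ multiplies it by $e^{O_N(\alpha)}$, and $\alpha=O_N(\alpha/|b|)$.

Finally, multiplying the entries of a vector by numbers $e^{\theta_j}$ with $|\theta_j|\le\beta$ multiplies its norm $\|\cdot\|_J$ by $e^{O_N(\beta)}$.
\end{proof}

The next lemma integrates the density over all the points from which a given point can be reached in one step.

\begin{lemma}\label{lem:conic}
For every $z\in(\C^*)^n$ and every $J$ with $|J|\ge2$,
\[
\int_\C\rho_J\big(z(\Lambda-s),s\big)\,d^2s=\frac12 .
\]
\end{lemma}

\begin{proof}
Let $w(s)=z(\Lambda-s)^2$. Its restriction to $J$ never vanishes, since the $\lambda_j$ are distinct. We have $w'=-2z(\Lambda-s)$, and therefore
\[
z(\Lambda-s)\wedge z(\Lambda-s)\Lambda=-\tfrac12\,w'\wedge w.
\]
So the integrand equals
\[
\frac{\|w\wedge w'\|_J^2}{4\pi\|w\|_J^4}=\frac1{16\pi}\,\Delta\log\|w\|_J^2 .
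\]
The function $\log\|w\|_J^2-4\log|s|$ is smooth at $s=\infty$. By Green's formula, the integral of the Laplacian is $8\pi$.
\end{proof}

The integral is one quarter of the normalized Fubini--Study area of a conic, an expression familiar from the theory of random zeros \cite{EK}.

\begin{proof}[Proof of Theorem \ref{thm:half}]
Let $J=\{1,\dots,n\}$. By Lemma \ref{lem:density} with $\alpha=\beta=0$, the shift at the point $y$ has density $\rho_J(y,\cdot)$. For fixed $s$, the substitution $y=z(\Lambda-s)$ preserves $\nu$. Hence
\begin{align*}
\int Pf\,d\nu&=\iint f\big(y(\Lambda-s)^{-1}\big)\rho_J(y,s)\,d^2s\,d\nu(y)\\
&=\int f(z)\int\rho_J\big(z(\Lambda-s),s\big)\,d^2s\,d\nu(z),
\end{align*}
and Lemma \ref{lem:conic} applies.
\end{proof}

\begin{example}
Let $A=\diag(1,-1)$. The variable $\zeta$ has the law of a ratio of independent complex Gaussians. Hence $s$ has the law of the solution of $y(\Lambda-s)x=0$, where $x$ is a standard Gaussian column vector. In terms of $w=y_1/y_2$, the step is
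\[
w\longmapsto-\frac{x_1}{x_2}\,w^2 .
\]
This map multiplies the area element of $\log w$ by $4$ and is two-to-one, which gives the factor $2/4$. Here the expansion responsible for global convergence is also the familiar quadratic convergence near $w=0$ and $w=\infty$.
\end{example}

\section{Deflation and the number of steps}\label{sec:main}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:all}. We first describe the effect of a deflation on the coordinates.

\begin{lemma}\label{lem:deflate}
Let $H\in\cH_m$, $m\ge2$, have an $\alpha$-frame $(X,\mu)$ on $J$ with coordinates $y$, and let $\alpha$ be small.
\begin{enumerate}[(i)]
\item For every $l\in J$, we have $b=O_N(\max_{j\ne l}|y_j/y_l|)$.
\item Let $|b|$ be small, and let $y_l$ be a coordinate of largest modulus. Then $a-\mu_l=O_N(|b|)$, and $y_j/y_l=O_N(|b|)$ for $j\ne l$.
\item In the situation of (ii), the leading block $H_1\in\cH_{m-1}$ has an $(\alpha+O_N(|b|))$-frame on $J\setminus\{l\}$, with coordinates
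\[
\tilde y\approx_{O_N(\alpha+|b|)}\big((\lambda_j-\lambda_l)y_j\big)_{j\ne l}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from $|y_l|\le\|X\|$ and
\[
|b|\le\|e_m^*(H-\mu_l)\|=\|y(\diag(\mu)-\mu_l)X^{-1}\|.
\]
The last row of the eigenvalue equation reads
\begin{equation}\label{eq:lastrow}
(\mu_j-a)y_j=bX_{m-1,j}.
\end{equation}
In (ii), the identity $\|yX^{-1}\|=1$ gives $1/y_l=O_N(1)$. Thus $a-\mu_l=O_N(|b|)$. For $j\ne l$ we then have $|\mu_j-a|\ge1/4N$, and \eqref{eq:lastrow} bounds $y_j$.

For (iii), apply Lemma \ref{lem:perturb}(i) to the perturbation that replaces $b$ by $0$. The $l$-th eigenvalue becomes $a$, and the other eigenvectors acquire a zero last entry. Deleting that entry, we get an $(\alpha+O_N(|b|))$-frame of $H_1$ with columns $\tilde x_j$, $j\neq l$. If $x_j$ denotes the $j$-th column of $X$ without its last entry, then $\tilde x_j-x_j=O_N(|b|)$.

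Let $h$ be the last column of $H$ without its last entry. By \eqref{eq:lastrow},
\[
(H_1+E_j)x_j=\mu_jx_j,\qquad E_j=\frac{b}{\mu_j-a}\,h\,e_{m-1}^* .
\]
The matrix $E_j$ is upper triangular and $O_N(|b|)$. By Lemma \ref{lem:perturb}(ii), $H_1+E_j$ has an eigenvector $x'=\tilde x_j+O_N(|b|)$ with last entry $e^{O_N(|b|)}\tilde y_j$. Its eigenvalue is the only one near $\lambda_j$, so $x'$ is proportional to $x_j$. The two vectors have norm close to $1$ and differ by $O_N(|b|)$, so the factor is $e^{O_N(|b|)}$. Therefore
\[
\tilde y_j=e^{O_N(|b|)}X_{m-1,j}=e^{O_N(|b|)}\,\frac{\mu_j-a}{b}\,y_j .
\]
Finally, $\mu_j-a=e^{O_N(\alpha+|b|)}(\lambda_j-\lambda_l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We attach to the computed run an ideal point of $(\C^*)^n$ that moves by exact translations. We then show that this point predicts the law of the shifts, and apply Lemma \ref{lem:conic}.

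\medskip

{\bf Parameters.} Put $M=u^{-1/25}$ and $N=M^{1/c}$, where $c\ge10$ is an absolute constant. We take $c$ so large that every $O_N(x)$ used below is at most $Mx$, and every number below $1/M$ is small. If the constant $C$ in the statement is large enough, then $N$ exceeds $n$, $\kappa$, $1/g$, $1/p$ and any prescribed absolute constant. Let
\[
t=\big\lceil C_1\big(n\log(n\kappa)+n\log\log(1/u)+\log(1/p)\big)\big\rceil,\qquad T_0=t+5n.
\]
The absolute constant $C_1$ is chosen at the end, independently of $c$ and $C$. We may assume $n\le t$ and $T_0\le N^2$.

From now on, $H$ is the active $m\times m$ block, and $s$ is the exact value of $a+\zeta b$. A step is {\bf global} if $|b|>M^{-8}$, and {\bf local} otherwise. We call a run {\bf regular} if the following conditions hold.
\begin{enumerate}[(a)]
\item $\|\varphi\|\le M$, and $|\varphi v_j|\ge1/M$ for all $j$.
\item In each of the first $T_0$ steps, $|\zeta|\le\sqrt{8T_0/p}$. In particular, $|\zeta|\le M$.
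\item In each global step among the first $T_0$ steps, $\operatorname{dist}(s,\operatorname{spec}A)\ge M^{-10}$.
\end{enumerate}
The $\varphi v_j$ are standard complex Gaussians, and $\Prob(|\zeta|>r)=1/(1+r^2)$. In a global step, the density of $s$ is at most $M^{16}/\pi$. So the three conditions fail with probabilities at most $2nM^{-2}$, $p/8$ and $nT_0M^{-4}$. A run is therefore regular with probability at least $1-p/2$.

We now follow a run for at most $T_0$ steps. Each estimate below uses (a)--(c) only up to the moment considered.

\medskip

{\bf Frames.} The initial matrix is $U^*(A+E)U$ with $E=O_N(u)$ (Section \ref{sec:givens}). By Lemma \ref{lem:perturb}(i), it has an $O_N(u)$-frame whose coordinates are, up to a common unimodular factor, $\varphi v_j/\|\varphi\|+O_N(u)$. By (a), they are $\approx_{M^4u}\varphi V$. In particular, the initial matrix is unreduced.

As long as $H$ has a frame with small $\alpha$, we have $\|H\|\le M$ and $|s|\le2M^2$. By Lemma \ref{lem:givens}, a computed step is then an exact step with shift $s$, preceded and followed by an $M^3u$-perturbation. By Lemmas \ref{lem:step} and \ref{lem:perturb}, it adds at most $2M^4u$ to $\alpha$, and the new coordinates satisfy
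\begin{equation}\label{eq:update}
y'\approx_{2M^4u}\big(y_j/(\tilde\mu_j-s)\big)_{j\in J},
\end{equation}
where the $\tilde\mu_j$ are the eigenvalues of the matrix to which the exact step is applied. By Lemma \ref{lem:deflate}, a deflation adds at most $Mu$ to $\alpha$.

There are fewer than $M$ steps and deflations. By induction, $H$ is always unreduced and has an $\alpha$-frame, with
\[
\alpha\le M^6u=M^{-19}.
\]
The same bound holds for $|\tilde\mu_j-\lambda_j|$.

\medskip

{\bf Local steps.} Suppose that $u<|b|\le M^{-8}$, and let $y_l$ be the largest coordinate. By Lemma \ref{lem:deflate}(ii) and condition (b), both $\lambda_l$ and $\tilde\mu_l$ lie within $3M^{-7}$ of $s$. The other $\tilde\mu_j$ are at distance at least $1/2N$ from $s$.

By \eqref{eq:update}, each ratio $|y_j/y_l|$, $j\ne l$, is multiplied by at most $M^{-6}$. So $y_l$ remains the largest coordinate, and Lemma \ref{lem:deflate}(i),(ii) gives $|b'|\le M^{-4}|b|$. After at most five such steps we reach $|b|\le u$, and the index $l$ is deflated.

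Thus the run consists of global steps and {\bf episodes}. An episode is a sequence of $r$ local steps, $0\le r\le5$, followed by the deflation of an index $l$. There are at most $n-1$ episodes. Hence it suffices to show that fewer than $t$ global steps are taken.

\medskip

{\bf The ideal point.} Define $z\in(\C^*)^n$ by the initial value $z^0=\varphi V$ and the rules
\begin{align*}
z_j&\longmapsto z_j/(\lambda_j-s),&& j\in J,&&\text{in a global step},\\
z_j&\longmapsto z_j(\lambda_j-\lambda_l)^{1-r},&& j\in J\setminus\{l\},&&\text{in an episode}.
\end{align*}
The remaining entries do not change.

We compare $z$ with the true coordinates. In a global step, condition (c) shows that replacing $\tilde\mu_j-s$ by $\lambda_j-s$ in \eqref{eq:update} changes logarithms by at most $2M^{-9}$. In a local step, replacing it by $\lambda_j-\lambda_l$, for $j\ne l$, changes them by at most $8NM^{-7}$. For a deflation, Lemma \ref{lem:deflate}(iii) gives an error of at most $2M^{-18}$.

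These errors add. Therefore $y\approx_{M^{-4}}z_J$ whenever a global step is about to be taken. At that moment $\alpha/|b|\le M^{-11}$, and Lemma \ref{lem:density} yields
\begin{equation}\label{eq:dominate}
\rho_H(s)\le\tfrac43\,\rho_J(z,s)\qquad\text{for all }s\in\C .
\end{equation}

Furthermore, a global step changes $\log|z_j|$ by at most $10\log M$, and an episode changes it by at most $4\log M$. So, right after the $t$-th global step, $z$ lies in the box
\[
\mathcal B=\{z\,:\,\big|\log|z_j|\big|\le 2t\log(1/u)\ \text{ for all }j\}.
\]

We normalize the Haar measure as $d\nu=\prod_j d^2z_j/\pi|z_j|^2$. Then $\nu(\mathcal B)=(8t\log(1/u))^n$. The density of $z^0$ with respect to $\nu$ is
\begin{equation}\label{eq:initial}
|\det V|^{-2}e^{-\|\varphi\|^2}\prod_j|\varphi v_j|^2\le\kappa^{2n}\|\varphi\|^{2n}e^{-\|\varphi\|^2}\le(n\kappa^2)^n .
\end{equation}

\medskip

{\bf Counting.} Consider a regular run with at least $t$ global steps, and let $s_1,\dots,s_t$ be the first $t$ global shifts. Its {\bf history} records, for each episode before the $t$-th global step, the index $l$, the length $r$, and the number of earlier global steps. There are at most $(7nt)^n$ histories.

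Fix a history. It determines the active set $J_k$ at the $k$-th global step. It also determines the value $w^k$ of the ideal point right after that step, as a function of $z^0,s_1,\dots,s_k$. Just before that step, the ideal point agrees on $J_k$ with $w^k(\Lambda-s_k)$.

Let $\mathcal E_k$ be the event that the $k$-th global step takes place, that (a)--(c) hold before it, and that the earlier episodes are those of the history. These events decrease with $k$, and $\mathcal E_k$ is decided before $s_k$ is drawn. On $\mathcal E_k$, the conditional density of $s_k$ satisfies \eqref{eq:dominate}. We condition successively at the global steps $t,t-1,\dots,1$, and then use \eqref{eq:initial}. This bounds $\Prob(\mathcal E_t\cap\{w^t\in\mathcal B\})$ by
\[
\Big(\frac43\Big)^t(n\kappa^2)^n\iint \mathbf 1_{\mathcal B}(w^t)\prod_{k=1}^t\rho_{J_k}\big(w^k(\Lambda-s_k),s_k\big)\,d\nu(z^0)\,d^2s_1\cdots d^2s_t .
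\]

For fixed shifts, $z^0\mapsto w^t$ is a translation, so we may take $w^t$ as the variable of integration. Then $w^k$ depends only on $w^t$ and $s_{k+1},\dots,s_t$. The variable $s_1$ now occurs only in the first factor, whose integral is $1/2$ by Lemma \ref{lem:conic}. The same then applies to $s_2$, and so on. The integral is therefore $2^{-t}\nu(\mathcal B)$.

Summing over histories, the probability of a regular run with at least $t$ global steps is at most
\[
\big(56\,n^2\kappa^2t^2\log(1/u)\big)^n\Big(\frac23\Big)^t\le\big(C_2\,n^4\kappa^2\log(1/u)\big)^n\Big(\frac23\Big)^{t/2}.
\]
Here $C_2$ is absolute, because $x^2(2/3)^{x/2}$ is bounded for $x=t/n\geq1$. The right hand side is at most $p/2$ if $C_1$ is large enough. Hence, with probability at least $1-p$, the run is regular and stops within $T_0$ steps.

\medskip

{\bf Backward error.} As long as the full matrix has norm at most $2$, condition (b) gives $|s|=O(\sqrt{T_0/p})$. By Section \ref{sec:givens}, each step is then a unitary similarity up to an error $O(n^2u\sqrt{T_0/p})$. The accumulated transformation $\widehat U$ receives an error $O(n^2u)$. The initial reduction contributes $O(n^3u)$, and each deflation contributes at most $u$. The total is $O(n^3T_0^2u/p)$. This is less than $1$, which also justifies the bound on the norm by induction.
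\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Let $G$ be a matrix of independent standard complex Gaussians. Put
\[
\sigma=\frac{\varepsilon\sqrt p}{4n},\qquad A=\tfrac12(A_0+\sigma G).
\]
By Markov's inequality, $\|\sigma G\|\le\varepsilon/2$ except with probability $p/4$. In that case $\|A\|\le 1$. By Lemma \ref{lem:gauss}, except with a further probability $p/4$, the spectrum of $A$ is simple and $\kappa,1/g\le(n/\varepsilon p)^{O(1)}$.

Apply Theorem \ref{thm:main} with failure probability $p/2$ and $u=(\varepsilon p/n)^{C'}$, for a large absolute constant $C'$. The number of steps is $O(n\ell)$, and $\|A-USU^*\|+\|\widehat U-U\|\le\varepsilon/4$. Consequently $\|A_0-U(2S)U^*\|\le\varepsilon$.
\end{proof}

\section{Appendix: Rounding errors and Gaussian perturbations}

We collect the facts about floating point arithmetic and about Gaussian matrices that were used above.

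\subsection{The computed step}\label{sec:givens}

The initial reduction first applies the Householder reflection that takes $\varphi^*$ to a multiple of $e_n$. It then reduces the rows from the bottom up, by reflections that fix $e_n$. We use the standard error analysis of products of reflections \cite[Chapter 6]{Wi1}, \cite[Chapter 19]{Hi}. For $\|A\|\le1$, the computed Hessenberg matrix equals $U^*(A+E)U$, with $U$ unitary and $\|E\|=O(n^3u)$. The computed transformation is within $O(n^3u)$ of $U$. The last row of $U^*$ is within $O(n^3u)$ of a unimodular multiple of $\varphi/\|\varphi\|$.

A QR step is computed explicitly. We subtract the shift and reduce to triangular form by $m-1$ rotations. If the last diagonal entry of the result is zero, we replace it by $u$. We then apply the inverse rotations on the right and add the shift. We assume that $n^2u$ is less than a small absolute constant.

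\begin{lemma}\label{lem:givens}
Let $H\in\cH_m$, and let the shift $s$ be available with error $O(u)(\|H\|+|s|)$. Then there are
\[
\epsilon=O\big(m^2u(1+\|H\|+|s|)\big)
\]
and an $\epsilon$-perturbation $\widetilde H$ of $H$ such that $\widetilde H-s$ is invertible and the computed matrix is an $\epsilon$-perturbation of $\QR_s(\widetilde H)$.
\end{lemma}

\begin{proof}
Subtracting the shift produces errors only on the diagonal. At stage $k$, let $x_k$ be the current $(k,k)$ entry. Row $k+1$ has not yet been rotated, so the entry below $x_k$ is $b_k$. Let $Q_k$ be the exact rotation of rows $k,k+1$ given by
\[
Q_k=\frac1{r_k}\begin{pmatrix}\overline{x_k}&\overline{b_k}\\-b_k&x_k\end{pmatrix},\qquad r_k=\sqrt{|x_k|^2+|b_k|^2}.
\]
Its entries are computed with relative error $O(u)$. Applying the computed rotation to a vector $v$ therefore gives $Q_kv+O(u)\|v\|$.

In column $k$, the algorithm stores $(r_k(1+\eta_k),0)$, with $\eta_k=O(u)$. This is the exact image of $(1+\eta_k)(x_k,b_k)$. It amounts to a relative error in $b_k$ and an error in position $(k,k)$. Carried back through $Q_1,\dots,Q_{k-1}$, the latter stays in rows $1,\dots,k$.

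In a column $j>k$, the error carried back through $Q_1,\dots,Q_k$ stays in rows $1,\dots,k+1$, and $k+1\le j$. A replacement of the last diagonal entry affects only the last column. Hence the computed triangular matrix $\widehat R$ is invertible and satisfies
\[
\widetilde H-s=Q\widehat R,\qquad Q=Q_1^*\cdots Q_{m-1}^*,
\]
for an $\epsilon$-perturbation $\widetilde H$ of $H$.

In the product $\widehat RQ$, the entry $(k+1,k)$ is the single product $\widehat R_{k+1,k+1}\,b_k/r_k$. It is computed with relative error $O(u)$. The entries below the subdiagonal remain zero. The errors in the other entries, including those from adding the shift, have total norm at most $\epsilon$.
\end{proof}

In the same way, applying the computed rotations to the remaining columns of the full matrix, or to $\widehat U$, agrees with applying the exact $Q_k$ up to a relative error $O(n^2u)$ in norm.

\subsection{Gaussian perturbations}

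Sharper estimates of the following kind are proved in \cite{BGKS}. We include a short argument that suffices for our purpose. Let $\omega(A)$ be the distance, in the Frobenius norm, from $A$ to the matrices with a multiple eigenvalue.

\begin{lemma}\label{lem:gauss}
If $\omega(A)>0$, then $g\ge\omega(A)$ and $\kappa\le\sqrt n\,(1+\|A\|/\omega(A))$. Moreover, if $A=A_0+\sigma G$, where $A_0$ is fixed and $G$ has independent standard complex Gaussian entries, then
\[
\Prob(\omega(A)\le r)\le16\,n^{10}r^2/\sigma^2 .
\]
\end{lemma}

\begin{proof}
Moving one diagonal entry of a Schur form by $g$ creates a multiple eigenvalue, so $g\ge\omega$. On the open ball of radius $\omega$ about $A$, each eigenvalue is a holomorphic function bounded by $\|A\|+\omega$. Its differential at $A$ is $E\mapsto\operatorname{tr}(\Pi_jE)$, so Cauchy's estimate gives $\|\Pi_j\|\le1+\|A\|/\omega$. The rows of $V^{-1}$ have norms $\|\Pi_j\|$, which proves the bound on $\kappa$.

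Let $\mathcal D$ be the discriminant of the characteristic polynomial. It has degree $d=n(n-1)$, and $\mathcal D(A)\ne0$ almost surely. Let $W$ be an independent copy of $G$. Denote by $\mathcal F$ the event that $\tau\mapsto\mathcal D(A+\tau W)$ has a root with $|\tau|\le R$, where $R=(2d)^{3/2}r$.

Condition on $W$ and on the component of $G$ orthogonal to $W$. The event $\mathcal F$ requires a standard Gaussian to lie within $R\|W\|_F/\sigma$ of one of at most $d$ points. Hence $\Prob(\mathcal F)\le dn^2R^2/\sigma^2$.

Now fix $A$ with $\mathcal D(A)\neq0$, and suppose that $\mathcal D(A+E)=0$ with $\|E\|_F\le r$. Expand $\mathcal D(A+\cdot)/\mathcal D(A)=1+\sum_k\mathcal D_k$ into homogeneous parts. For some $k$ we have $|\mathcal D_k(E)|\ge2^{-k}$.

Condition on the component of $W$ orthogonal to $E$. Then $\mathcal D_k(W)$ is a polynomial of degree $k$ in a standard Gaussian, with leading coefficient of modulus at least $(2r)^{-k}$. With probability at least $1/2$, this Gaussian is at distance at least $(2d)^{-1/2}$ from all the roots. In that case $|\mathcal D_k(W)|\ge(d/R)^k$.

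But $\mathcal D_k(W)$ is the $k$-th coefficient of $\mathcal D(A+\tau W)/\mathcal D(A)=\prod_i(1-\tau/\tau_i)$, and so it is at most $(d/\min|\tau_i|)^k$ in modulus. Thus $\mathcal F$ occurs. We conclude that
\[
\Prob(\omega(A)\le r)\le2\,\Prob(\mathcal F)\le16\,d^4n^2r^2/\sigma^2.\qedhere
\]
\end{proof}

\begin{thebibliography}{BGKS}

\bibitem[Am]{Am} N. Amsel et al., \emph{Linear systems and eigenvalue problems: open questions from a Simons workshop}, arXiv:2602.05394.

\bibitem[BGKS]{BGKS} J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava, \emph{Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time}, Found. Comput. Math. 23 (2023), 1959--2047.

\bibitem[BGS1]{BGS1} J. Banks, J. Garza-Vargas and N. Srivastava, \emph{Global convergence of Hessenberg shifted QR I: Exact arithmetic}, arXiv:2111.07976.

\bibitem[BGS2]{BGS2} J. Banks, J. Garza-Vargas and N. Srivastava, \emph{Global convergence of Hessenberg shifted QR II: Finite arithmetic}, SIAM J. Matrix Anal. Appl. (2025), arXiv:2205.06810.

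\bibitem[BS]{BS} S. Batterson and J. Smillie, \emph{Rayleigh quotient iteration for nonsymmetric matrices}, Math. Comp. 55 (1990), 169--178.

\bibitem[Co]{Co} M. J. Colbrook, \emph{Schur decomposition with logarithmic precision in cubic time up to logarithmic factors}, arXiv:2611.29923.

\bibitem[Da]{Da} D. Day, \emph{How the QR algorithm fails to converge and how to fix it}, technical report, Sandia National Laboratories, 1996.

\bibitem[DNT]{DNT} P. Deift, T. Nanda and C. Tomei, \emph{Ordinary differential equations and the symmetric eigenvalue problem}, SIAM J. Numer. Anal. 20 (1983), 1--22.

\bibitem[EK]{EK} A. Edelman and E. Kostlan, \emph{How many zeros of a random polynomial are real?}, Bull. Amer. Math. Soc. 32 (1995), 1--37.

\bibitem[Fr]{Fr} J. G. F. Francis, \emph{The QR transformation, I and II}, Comput. J. 4 (1961--62), 265--271 and 332--345.

\bibitem[Hi]{Hi} N. J. Higham, \emph{Accuracy and Stability of Numerical Algorithms}, 2nd ed., SIAM, 2002.

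\bibitem[LST1]{LST1} R. S. Leite, N. C. Saldanha and C. Tomei, \emph{An atlas for tridiagonal isospectral manifolds}, Linear Algebra Appl. 429 (2008), 387--402.

\bibitem[LST2]{LST2} R. S. Leite, N. C. Saldanha and C. Tomei, \emph{Dynamics of the symmetric eigenvalue problem with shift strategies}, Int. Math. Res. Not. (2013), arXiv:1108.6030.

\bibitem[Ma]{Ma} K. Mahler, \emph{An application of Jensen's formula to polynomials}, Mathematika 7 (1960), 98--100.

\bibitem[MT]{MT} D. Mart\'inez Torres and C. Tomei, \emph{Diagonalization of the Toda flow on conjugacy classes of matrices with simple spectrum}, arXiv preprint, September 2025.

\bibitem[Mo]{Mo} J. Moser, \emph{Finitely many mass points on the line under the influence of an exponential potential -- an integrable system}, Lecture Notes in Phys. 38, Springer, 1975, 467--497.

\bibitem[PL]{PL} B. N. Parlett and J. Le, \emph{Forward instability of tridiagonal QR}, SIAM J. Matrix Anal. Appl. 14 (1993), 279--316.

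\bibitem[PW]{PW} G. Peters and J. H. Wilkinson, \emph{Inverse iteration, ill-conditioned equations and Newton's method}, SIAM Rev. 21 (1979), 339--360.

\bibitem[Sh]{Sh} N. Shao, \emph{Stabilizing the Rayleigh--Ritz procedure by randomization}, arXiv:2604.01037.

\bibitem[Sm]{Sm} S. Smale, \emph{Complexity theory and numerical analysis}, Acta Numer. 6 (1997), 523--551.

\bibitem[Sy]{Sy} W. W. Symes, \emph{The QR algorithm and scattering for the finite nonperiodic Toda lattice}, Phys. D 4 (1982), 275--280.

\bibitem[Wi1]{Wi1} J. H. Wilkinson, \emph{The Algebraic Eigenvalue Problem}, Clarendon Press, 1965.

\bibitem[Wi2]{Wi2} J. H. Wilkinson, \emph{Global convergence of tridiagonal QR algorithm with origin shifts}, Linear Algebra Appl. 1 (1968), 409--420.

\end{thebibliography}

\end{document}
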